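\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbb P}
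\newcommand{\FF}{\mathbb F}
\newcommand{\bd}{\mathbf d}
\newcommand{\Zl}{\mathbb Z[\tfrac1\ell]}
\newcommand{\oT}{\overline T}

\begin{document}

\title{Algebraic moduli of perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that universally locally acyclic families of perverse sheaves on a projective scheme have algebraic moduli. With finite coefficients and fixed numerical invariants they form, up to universal homeomorphism, a separated Deligne--Mumford stack of finite type, whose coarse space is affine over a projective variety of discriminants. This holds in every dimension and over any $\Zl$-scheme. The singularities may move and collide, and the ramification may be wild. In characteristic $0$ the stack is proper and its coarse space is projective. As an application, we give a criterion for good reduction of a perverse sheaf over a regular base of any dimension.
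\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Coherent sheaves on a projective variety have algebraic moduli. The construction starts from the right notion of a family, flatness, and from a numerical invariant, the Hilbert polynomial. For \'etale sheaves, the prototype of a moduli space is the Hurwitz space: a tame cover of the line moves when its branch points move, and the resulting space is finite over the space of branch divisors. This picture is hard to extend. In higher dimensions the branch locus acquires arbitrary singularities, and in characteristic $p$ a cover can move while its branch locus stays fixed.

Hansen and Scholze \cite{HS} supplied the notion of a family. They construct a relative perverse $t$-structure for any $X\to S$, and show that it preserves universal local acyclicity, which plays the role of flatness. They also show that families satisfy arc-descent, commute with filtered colimits of rings, and satisfy the valuative criterion of properness. These are formal properties of the functor of points of a proper algebraic stack, and it is natural to ask whether such a stack exists. We prove that it does in characteristic $0$. In general we prove algebraicity after fixing an analogue of the Hilbert polynomial, and we find that wild ramification makes the moduli space affine, instead of finite, over the space of branch data.

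Let $\ell$ be a prime. All schemes are qcqs $\Zl$-schemes. Let $L/\mathbb Q_\ell$ be a finite extension with uniformizer $\lambda$ and residue field $\FF$. Unless we say otherwise, $\Lambda=\cO_L/\lambda^r$ for some $r\geq1$, and we put $\overline A=A\otimes^{\mathbb L}_\Lambda\FF$. A \emph{family} on $X/S$ is a perfect-constructible complex $A$ of $\Lambda$-modules on $X$ that is universally locally acyclic over $S$, and such that $\overline A$ is perverse on all geometric fibres. For $\Lambda=\FF$ these are the objects of the category $\mathrm{Perv}^{\mathrm{ULA}}(X/S)$ of \cite{HS}. Over a field they are the $\Lambda$-flat perverse sheaves.

Let $A$ be such a sheaf on $\PP^n$ over an algebraically closed field. Let $\chi_i$ be the Euler characteristic of $\overline A$ on a general $i$-plane, with $\chi_i=0$ for $i<0$. The \emph{degrees} of $A$ are the nonnegative integers
\[
d_i(A)=(-1)^{n-i}(\chi_i-2\chi_{i-1}+\chi_{i-2}),\qquad 0\leq i\leq n.
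\]
For $i\geq1$ there is an effective divisor $D_i(A)$ of degree $d_i(A)$ on the Grassmannian $\Gr_{i-1}$ of $(i-1)$-planes, which records where the cohomology of $A$ on a plane degenerates (Section~\ref{sec:disc}). We call $D(A)=(D_i(A))_i$ the \emph{discriminant}. For $n=1$ it is the conductor divisor, and in general it is a variant for sheaves of the Chow form and the associated hypersurfaces of \cite{GKZ}. For $\bd=(d_0,\ldots,d_n)$, put
\[
\Ch_\bd=\prod_{i=1}^n|\cO_{\Gr_{i-1}}(d_i)|,\qquad G_\bd=\prod_{i=0}^n\GL_{d_i}(\Lambda).
\]
Thus $\Ch_\bd$ is a product of projective spaces, and $G_\bd$ is a finite group.

\'Etale sheaves do not see universal homeomorphisms. We therefore replace a scheme $M$ by the associated h-sheaf $M^h$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X\subset\PP^n_S$ be a finitely presented closed subscheme. Let $\cP^\bd_{X/S}$ be the stack sending an $S$-scheme $T$ to the groupoid of families on $X_T/T$ all of whose geometric fibres have degrees $\bd$.
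\begin{enumerate}
\item[{\rm (i)}] The discriminant defines a map $\cP^\bd_{X/S}\to\Ch_{\bd,S}^h$.
\item[{\rm (ii)}] There is an \'etale cover of $\Ch_{\bd,S}$ by affine schemes $B$ over which $\cP^\bd_{X/S}$ becomes isomorphic to $[M^h/G_\bd]$, for an affine $B$-scheme $M$ of finite presentation with an action of $G_\bd$.
\item[{\rm (iii)}] The map $M\to B$ is finite over the open set where $|G_\bd|$ is invertible.
\end{enumerate}
\end{theorem}

Over a field this can be said without h-sheaves.

\begin{corollary}\label{cor:field}
Let $X\subset\PP^n_k$ be a projective scheme over a perfect field $k$.
\begin{enumerate}
\item[{\rm (i)}] If $k$ has characteristic $0$, then the stack of all families on $X$, restricted to seminormal $k$-schemes, is represented by a disjoint union of proper Deligne--Mumford stacks with projective coarse spaces.
\item[{\rm (ii)}] If $k$ has characteristic $p$, then $\cP^\bd_{X/k}$, restricted to perfect $k$-schemes, is represented by a separated Deligne--Mumford stack that is perfectly of finite type. Its coarse space is affine over $\Ch_{\bd,k}$.
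\end{enumerate}
\end{corollary}

\begin{example}\label{ex:kummer}
Let $X=\PP^1$ and $\bd=(1,2)$, and suppose that $\Lambda=\FF$ contains a primitive $p$-th root of unity. In characteristic $0$, the Kummer sheaf of order $p$ attached to $(x-a)/(x-b)$ gives a point with discriminant $[a]+[b]$. Over $\mathbb Z[\zeta_p]$, substitute $a=b-(\zeta_p-1)^pc$. The reduction modulo $\zeta_p-1$ is the Artin--Schreier sheaf of $c/(x-b)$, which has discriminant $2[b]$ for all $c\neq0$. So the map in (iii) need not be finite at primes dividing $|G_\bd|$.

As $c\to\infty$, the nearby cycles of this Artin--Schreier sheaf vanish (compare \cite[Remark 6.2]{HS}). Its distinct scalar automorphisms then have the same specialization. Hence the stack of all families is not Deligne--Mumford in characteristic $p$, and a condition such as constancy of the degrees is necessary.
\end{example}

\begin{remark}\label{rem:adic}
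A family with $\cO_L$-coefficients is a compatible system of families modulo $\lambda^r$. The charts $B$ do not depend on $r$, and the sheaves $M^h$ form a tower whose transition maps are finite up to universal homeomorphism. Thus the $\ell$-adic moduli problem is a limit of such a tower. It is the sheaf $\overline A$ that decides whether a degeneration stays in the moduli space.
\end{remark}

In \cite[Remark 1.11]{HS}, a perverse sheaf on the generic fibre of $X\to S$ is said to have good reduction if it extends to a family. Over a trait this is a condition on the action of inertia on nearby cycles, and bases of higher dimension are left aside there. A skyscraper sheaf at $[s:t]\in\PP^1$ over the $(s,t)$-plane shows that there is a further obstruction. We show that it is detected by the discriminant.

\begin{theorem}\label{thm:goodreduction}
Let $S$ be an integral noetherian scheme with generic point $\eta$, let $X\subset\PP^n_S$ be closed, and let $A$ be a $\Lambda$-flat perverse sheaf on $X_\eta$ of degrees $\bd$. Let $S^\flat\subset\Ch_{\bd,S}$ be the closure of the point $D(A)$.
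\begin{enumerate}
\item[{\rm (i)}] Suppose that $S$ is regular. Then $A$ extends to a family of constant degrees over $S$ if and only if it does so over all local rings of codimension one, and $S^\flat\to S$ is finite. This also holds for $\Lambda=\cO_L$.
\item[{\rm (ii)}] Suppose that $S$ is of finite type over a field of characteristic $0$. Then $A$ extends to a family over a finite cover of $S^\flat$. Conversely, a dominant map $S'\to S$ from a normal variety over which $A$ extends factors through $S^\flat$.
\end{enumerate}
\end{theorem}

Constancy of the degrees is automatic when $|G_\bd|$ is invertible on $S$, so in that case (i) characterizes good reduction. Part (ii) is a canonical flattening theorem.

Let us describe the proof of Theorem~\ref{thm:main}. There is no infinitesimal deformation theory, so Artin's criteria are not available. The results of \cite{HS} give schemes $T$ with proper maps to the moduli problem, and the difficulty is to contract the fibres of these maps. For this we must construct functions on $T$. An exact faithful functor $\Phi$, a form of Beilinson's basic lemma \cite[Lemma 3.3]{Beilinson}, turns perverse sheaves into local systems on the complement of the discriminant. This reduces the construction of functions to the following statement about finite covers.

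\begin{theorem}\label{thm:covers}
Let $B$ be affine of finite type over $\Zl$, let $U\subset\mathbb A^N_B$ be an affine open subset containing the zero section, and let $G$ be a finite group. Let $\Cov(T)$ be the set of isomorphism classes of $G$-torsors on $U_T$ trivialized along the zero section. Then $\Cov$ is a filtered union of closed subsheaves $Z^h$, with $Z$ affine of finite type over $B$.
\end{theorem}

Here there are two sources of functions. The leading coefficient of the discriminant of a cover of curves shows that the base of a nonconstant family of covers has a nonconstant function. Taylor coefficients of algebraic functions give sections of an ample line bundle that blow up wherever the cover degenerates. An extension theorem of Runge type combines the two, in an induction modelled on Keel's \cite{Keel}. Functions are constructed first in characteristic $p$, and then lifted to mixed characteristic. A separate argument shows that perverse sheaves of given degrees form a bounded family.

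Let us comment on earlier work. Tame Hurwitz spaces over the integers go back to Fulton \cite{Fulton}; see \cite{ACV} for their compactification. Moduli of wild covers of a fixed affine curve or punctured disc were constructed by Harbater \cite{Harbater} for $p$-groups, and by Pries \cite{Pries}, Tonini--Yasuda \cite{TY1} and Zhang \cite{Zhang} for further classes of groups. For arbitrary groups and the punctured disc, Tonini--Yasuda \cite{TY2} construct a piecewise moduli space. In higher dimensions there are finiteness theorems and Betti number bounds for sheaves of bounded ramification, due to Hiranouchi \cite{Hiranouchi} and Hu--Teyssier \cite{HuTeyssier}, and our degrees are close in spirit to Sawin's complexity \cite{Sawin}. The moduli stacks of perverse sheaves of Haine--Porta--Teyssier \cite{HPT} and Lampetti \cite{Lampetti} answer a complementary question: there the stratified space is fixed and the coefficient ring varies.

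\section{Extending families}

From now on $V$ denotes a valuation ring with algebraically closed fraction field $K$, unless we say otherwise. A local system is a locally free $\Lambda$-module of finite rank, placed in degree $0$. We use the following results.

\begin{theorem}[Hansen--Scholze]\label{thm:HS}
Let $X\to S$ be separated and of finite presentation.
\begin{enumerate}
\item[{\rm (i)}] Families on $X_T/T$ form a stack for the arc-topology on $S$-schemes $T$. It is finitary, that is, it commutes with filtered colimits of rings. The same holds for universally locally acyclic complexes.
\item[{\rm (ii)}] Over $V$, restriction to the generic fibre is an equivalence, both for universally locally acyclic complexes and for families. Its inverse is $Rj_*$.
\item[{\rm (iii)}] Over an integral base, a universally locally acyclic complex is a family if its generic fibre is. Over a normal integral base, restriction of families to the generic fibre is fully faithful.
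\end{enumerate}
\end{theorem}

See \cite[Proposition 3.7, Theorem 4.1, Lemmas 6.3 and 6.4, Theorems 6.7 and 6.8]{HS}. Full faithfulness is stated there for regular coefficient rings. The proof shows that the cone of $\overline A\to Rj_*j^*\overline A$ lies in relative perverse degrees $\geq1$. This passes to $A$, which is an iterated extension of copies of $\overline A$.

We need to extend families across a divisor without blowing up away from it. The argument refines that of \cite[Lemma 3.9]{HS}.

\begin{proposition}\label{prop:extend}
Let $T_0$ be integral of finite type over $\Zl$, let $X/T_0$ be separated of finite type, and let $\Delta\subset T_0$ be an effective Cartier divisor. Let $A$ be a family over $T_0\setminus\Delta$. Then there are a finite surjection $T_1\to T_0$, with $T_1$ integral, and a normalized blow-up $\oT\to T_1$ with centre over $\Delta$, such that the pullback of $A$ extends to a family over $\oT$.
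\end{proposition}

\begin{proof}
Consider the cofiltered system of all such $\oT$, with function fields inside a fixed algebraic closure. Its limit is a quasicompact locally ringed space. Let $\cO$ be one of its local rings. We claim that $A$ extends over $\cO$.

Let $f\in\cO$ be an equation of $\Delta$, which we may assume is not a unit. The domain $\cO$ is absolutely integrally closed, and every finitely generated ideal containing a power of $f$ is principal. So the elements outside $\mathfrak p=\bigcap f^m\cO$ are exactly the divisors of powers of $f$. It follows that $V=\cO/\mathfrak p$ is an absolutely integrally closed valuation ring with fraction field $V[1/f]$. The monomorphisms $\Spec\cO[1/f]\to\Spec\cO$ and $\Spec V\to\Spec\cO$ form an arc-cover, and their intersection is $\Spec V[1/f]$. The claim now follows from Theorem~\ref{thm:HS}(i) and (ii).

By finitariness and quasicompactness, $A$ extends Zariski locally on some $\oT$. The local extensions glue by Theorem~\ref{thm:HS}(iii).
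\end{proof}

Let $U$ be a smooth separated $V$-scheme with geometrically connected fibres. We call the generic point of the special fibre the \emph{Gauss point}. Its local ring is a valuation ring with divisible value group. Its inertia group $I$ is therefore pro-$p$, where $p$ is the residue characteristic, and is trivial if $p=0$. If $\cK$ is universally locally acyclic, then by Theorem~\ref{thm:HS}(ii)
\begin{equation}\label{eq:gauss}
\text{the stalk of $\cK$ at the Gauss point is the $I$-invariant part of its generic stalk.}
\end{equation}
Taking $I$-invariants is exact and gives a direct summand. We call a sheaf or torsor on $U_K$ \emph{unramified} if $I$ acts trivially on its generic stalk. This is automatic if $p$ does not divide the order of the monodromy group.

\begin{lemma}\label{lem:purity}
\begin{enumerate}
\item[{\rm (i)}] Let $T$ be integral of finite type over $\Zl$, and let $U\to T$ be smooth and separated with geometrically connected fibres. Let $\cK$ be a universally locally acyclic complex on $U$ whose generic fibre is a local system of rank $d$. The set $T^\circ$ of points $t$ such that $\cK_t$ has generic rank $d$ is open, and $\cK$ is a local system over $T^\circ$.
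\item[{\rm (ii)}] For $U/V$ as above, an unramified local system or torsor under a finite group on $U_K$ extends to $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:gauss}, the generic stalk of each $\cK_t$ is free and in degree $0$, and its rank can only drop under specialization. The rank is a constructible function, so $T^\circ$ is open. Being a local system descends along proper surjections. By \cite{deJong} we may thus assume that $T=T^\circ$ is regular. At the generic point of a fibre, the specialization map from the stalk of $\cK$ to its generic stalk is an isomorphism. By Zariski--Nagata purity, the generic fibre of $\cK$ therefore extends to a local system on $U$. It agrees with $\cK$ by Theorem~\ref{thm:HS}(iii), applied after a shift.

For (ii), descend $U$ and the universally locally acyclic extension to a finitely generated subring of $V$, and apply (i). For a torsor, apply this to the local system given by the regular representation.
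\end{proof}

\section{Semiaffine schemes}

Let $B$ be affine of finite type over $\Zl$. By a sheaf we mean an h-sheaf of sets on separated $B$-schemes of finite type, extended to all $B$-schemes by filtered colimits. The letters $T$, $T'$ denote separated $B$-schemes of finite type. Isomorphisms of sheaves can be tested on the rings $V$, and $T^h(V)=T(V)$; see \cite{GabberKelly}. Following \cite{GoodmanLandman}, we call $T$ \emph{semiaffine} if it is proper over an affine scheme of finite type.

\begin{definition}
A sheaf $\cF$ is \emph{separated} if the equalizer of any two sections over any $T$ is given by a closed subscheme of $T$. It is \emph{rigid} if every section over a connected proper scheme over an algebraically closed $B$-field is constant on closed points. A map $\cF\to\cF'$ is \emph{proper} if $\cF(V)=\cF(K)\times_{\cF'(K)}\cF'(V)$ for all $V$.
\end{definition}

To prove that $\cF$ is separated, it suffices to check that $\cF(V)\to\cF(K)$ is always injective, and that the set of points where two sections agree is constructible. If $\cF$ is separated, then $T\times_\cF T'$ is closed in $T\times_BT'$, and it is a proper $T'$-scheme when $T\to\cF$ is proper. If $\cF$ is also rigid, then its sections descend along proper surjections with geometrically connected fibres. Indeed, the two pullbacks to the fibre product agree at all geometric points.

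\begin{proposition}\label{prop:quotient}
Let $\cF$ be separated and rigid, and let $T\to\cF$ be proper. Assume that $T$ is semiaffine and that $T_{\mathbb Q}$ is proper over $B_{\mathbb Q}$. Then there is a proper surjection $T\to Z$, with $Z$ affine of finite type over $B$, such that $Z^h$ is the image of $T$ in $\cF$. This is a closed subsheaf. A section of $\cF$ over $T'$ lies in it if it does so at the generic points of $T'$.
\end{proposition}

\begin{proof}
The scheme $T_1=\Spec\cO(T)$ is of finite type, and $T\to T_1$ is a proper surjection with geometrically connected fibres. So the map to $\cF$ descends to a proper map $T_1\to\cF$. The reduced scheme $E=T_1\times_\cF T_1$ is affine, and proper over $T_1$. It is thus a finite set-theoretic equivalence relation on $T_1$.

As $T_{1,\mathbb Q}$ is finite over $B_{\mathbb Q}$, its geometric quotient exists \cite[Section 3]{Kollar}. By a theorem of Witaszek \cite[Theorem 1.4]{Witaszek}, a finite set-theoretic equivalence relation on a separated scheme of finite type over an excellent base has a geometric quotient, a separated algebraic space of finite type, provided that it has one over $\mathbb Q$. Let $Z=T_1/E$. The map $T_1\to Z$ is finite and surjective, so $Z$ is affine by Chevalley's theorem. Both $Z^h$ and the image of $T$ are the quotient of $T_1^h$ by $E^h$. The last two assertions hold because $T\times_\cF T'\to T'$ is proper.
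\end{proof}

Next we give a criterion for being semiaffine. Let $T\subset\oT$ be open. A \emph{boundary arc} is a map $\Spec V'\to\oT$, with $V'$ any valuation ring of rank $1$, that sends the generic point into $T$ and the closed point outside $T$. We say that a line bundle $\mathcal A$ on $\oT$ \emph{detects the boundary} if for every boundary arc the image of $H^0(T,\mathcal A)$ in $\mathcal A\otimes\Frac V'$ is unbounded.

\begin{proposition}\label{prop:runge}
Let $\oT$ be integral and projective over an affine scheme of finite type over $\mathbb Z$, and let $T\subset\oT$ be a normal dense open subset. Let $F$ be an effective Cartier divisor on $\oT$ such that $\cO(-F)$ is ample and detects the boundary. Assume that $W=F\cap T$ is killed by a nonzero integer, and that $W_{\mathrm{red}}$ is semiaffine. Then $T$ is semiaffine.
\end{proposition}

\begin{proof}
Along a nilpotent thickening of schemes killed by a nonzero integer, some power of any function lifts: sufficiently divisible powers of local lifts agree. In particular $W$ is semiaffine. We may replace $F$ by a multiple. We may also blow up $\oT$ outside $T$, replacing $F$ by a large multiple plus the exceptional divisor.

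\emph{Step 1. We may assume that $\oT\setminus T$ is the support of an effective Cartier divisor $\partial$ that is nef on the closure of $W$.} After a blow-up, $j:T\to\oT$ is affine. Choose functions $h_1,\ldots,h_s$ defining a proper map $W\to\mathbb A^s$. Then $W\to\oT\times\mathbb A^s$ is a closed immersion. So the submodule $\mathcal H\subset j_*\cO_W$ generated by $1$ and the $h_i$ generates $j_*\cO_W$ as an algebra. Choose a coherent $\mathcal H'\subset j_*\cO_T$ that contains $1$, generates $j_*\cO_T$ as an algebra, and has image $\mathcal H$. On the blow-up of the fractional ideal $\mathcal H'$, let $\partial$ be the zero divisor of the section $1$ of $\mathcal H'\cdot\cO$. Its complement is $T$, and on the closure of $W$ the bundle $\cO(\partial)$ is generated by $1$ and the $h_i$.

Let $\cO$ be a valuation ring of the function field with centre on $\partial$, and let $f$ be a local equation of $\partial$. Localizing $\cO/\bigcap f^m\cO$ at the radical of $(f)$ gives a boundary arc $V'$. A function on $T$ whose value on this arc is not in $V'$ does not lie in $\cO$.

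\emph{Step 2. For each $m$ there are a projective modification $\oT'\to\oT$ that is an isomorphism over $T$, and a Cartier divisor $E\geq m\partial$ supported outside $T$, such that $E-2F$ is ample.} We may assume that $\cO(-F)$ is globally generated. For each $\cO$ as above, there is a $g\in H^0(T,\cO(-F))$ with $(f^mg)^{-1}\in\cO$ in a local trivialization of $\cO(-F)$, because this bundle detects the boundary. For valuation rings centred on $T$, a global section has this property. These are open conditions on the Riemann--Zariski space of $\oT$, so finitely many sections $g_0,\ldots,g_e$ suffice. We include among them global generators of $\cO(-F)$. Let $\oT'$ be the normalized closure of the graph of $(g_i):T\to\PP^e$. The pullback of $\cO(1)$ is $\cO(E-F)$ with $E\geq m\partial$. As $\oT'$ is finite over $\oT\times\PP^e$, the divisor $E-2F$ is ample.

\emph{Step 3. Some power of any function $h$ on $W$ extends to $T$.} Let $\overline W\subset F$ be the schematic closure of $W$. By Fujita's vanishing theorem over a noetherian ring \cite[Theorem 1.5]{Keeler}, there is a $k_0\geq1$ with
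\[
H^1(\overline W,\cO(-kF+b\partial))=0\qquad(k\geq k_0,\ b\geq0).
\]
The kernel of $\cO_F\to\cO_{\overline W}$ is supported on $\partial$. So for some $c$ the map $\cO_F\to\cO_F(c\partial)$ factors through $\cO_{\overline W}$. It follows that for $k\geq k_0$ and $b\geq0$, the image of a class under
\[
H^1(\oT,\cO(-kF+b\partial))\longrightarrow H^1(\oT,\cO(-kF+(b+c)\partial))
\]
vanishes on $F$, and hence comes from $H^1(\oT,\cO(-(k+1)F+(b+c)\partial))$.

A power of $h$ lifts to $k_0F\cap T$, and then to a section of $\cO_{k_0F}(b\partial)$ for some $b\geq0$. The obstruction $\xi\in H^1(T,\cO(-k_0F))$ to extending it to $T$ thus comes from $H^1(\oT,\cO(-k_0F+b\partial))$. By the previous paragraph, $\xi$ comes from $H^1(\oT,\cO(-kF+(c+1)k\partial))$ for all large $k$. Apply Step 2 with $m=2(c+1)$. Then $\xi$ comes from $H^1(\oT',\cO(\frac k2(E-2F)))$ for all large even $k$. By Serre vanishing, $\xi=0$.

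\emph{Step 4. Conclusion.} Let $\cO$ be a valuation ring centred on $\partial$, with boundary arc $V'$. If the generic point of the arc is not in $W$, then sections of $\cO(-F)\subset\cO_T$ give functions that are unbounded on it. If it is in $W$, then some $h_i$ is not in $V'$, and a power of $h_i$ extends to $T$. In both cases some $g\in\cO(T)$ is not in $\cO$. By compactness of the constructible topology on the Riemann--Zariski space, finitely many $g$ suffice for all $\cO$. Together with the coordinates of the affine base, they define a map from $T$ to affine space. Every valuation ring of the function field that contains these functions is centred on $T$, so this map is proper.
\end{proof}

\section{Moduli of covers}

In this section we prove Theorem~\ref{thm:covers}, and we keep its notation. Finite \'etale covers satisfy h-descent, and pointed torsors have no automorphisms, so $\Cov$ is a sheaf. It is separated. Indeed, $\Cov(V)\to\Cov(K)$ is injective because $U_V$ is normal. Also, two pointed torsors agree on a geometric fibre exactly when the marked component of their scheme of isomorphisms has degree $1$, which is a constructible condition. The sheaf $\Cov$ is rigid by Lemma~\ref{lem:liouville} below. By Lemma~\ref{lem:purity}(ii), it is proper over $B[1/|G|]$. Therefore
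\begin{equation}\label{eq:tame}
\text{if $T\to\Cov$ is proper, then $T$ is proper over $B$ after inverting $|G|$.}
\end{equation}

\begin{lemma}\label{lem:models}
Let $T_0$ be integral and projective over $B$, let $\Delta\subset T_0$ be an effective Cartier divisor, and let $\xi\in\Cov(T_0\setminus\Delta)$. There are a scheme $\oT$ as in Proposition~\ref{prop:extend} and a dense open $T\subset\oT$ such that $\xi$ extends to a proper map $T\to\Cov$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:extend} to the shift of the local system given by the regular representation. Let $T\subset\oT$ be the open set of Lemma~\ref{lem:purity}(i). As $T$ is normal, the torsor and its marking extend over $T$. Suppose that the torsor at a $K$-point of $T$ extends over $V$. The point extends to a $V$-point of $\oT$, which lies in $T$ by \eqref{eq:gauss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
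Call a geometric point of $\Cov$ \emph{good} if it lies in the image of a proper map from a semiaffine scheme. By Proposition~\ref{prop:quotient} and \eqref{eq:tame}, a map $T'\to\Cov$ that is good at the generic points factors through a closed subsheaf $Z^h$ with $Z$ affine. So we have to show that all points are good.

We note a consequence of such a factorization when $T'\to\Cov$ is proper:
\begin{equation}\label{eq:graph}
\text{$T'\times_\Cov Z$ is semiaffine, and its map to $T'$ is a finite universal homeomorphism.}
\end{equation}
Indeed, both projections are proper, and the one to $T'$ is bijective on geometric points. If moreover $T'$ is killed by a nonzero integer, then powers of functions descend to $T'_{\mathrm{red}}$, which is therefore semiaffine.

First let $\xi$ be a point of characteristic $p$. We use induction on the least transcendence degree $\delta$ over $\FF_p$ of an algebraically closed $B$-field over which $\xi$ is defined. Spreading out, compactifying and applying Lemma~\ref{lem:models}, we get a normal quasiprojective $\FF_p$-variety $T$ of dimension $\delta$ and a proper map $T\to\Cov$ with geometric generic point $\xi$.

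We claim that the function field of $T$ is algebraic over $K_0=\Frac\cO(T)$. Choose a finitely generated $\cO(B)$-algebra $R_0\subset\cO(T)$ with fraction field $K_0$. The generic fibre $T_{K_0}$ is normal and has ring of functions $K_0$. Let $T'$ be the normalization of a component of $T_{\overline K_0}$. The minimal polynomial of a function on $T'$ has coefficients in $\cO(T_{K_0})$, so $\cO(T')=\overline K_0$. By Lemma~\ref{lem:liouville}, $\xi$ is defined over $\overline K_0$. The claim follows from the minimality of $\delta$.

Now choose an integral compactification $\oT$ of $T$ that is projective over $R_0$. By the claim, $\oT\to\Spec\cO(\oT)$ is birational, hence a blow-up. Let $F$ be its exceptional divisor, so that $-F$ is ample. After passing to a multiple, $\cO(-F)$ detects the boundary, by Lemma~\ref{lem:taylor}. The scheme $W=F\cap T$ has dimension less than $\delta$ and is proper over $\Cov$. By induction and \eqref{eq:graph}, $W_{\mathrm{red}}$ is semiaffine. By Proposition~\ref{prop:runge}, $T$ is semiaffine, and $\xi$ is good.

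Finally let $\xi$ have characteristic $0$. As before, we find $T\subset\oT$ with $\oT$ projective over $B$, and a proper map $T\to\Cov$ with generic point $\xi$. By \eqref{eq:tame}, $T$ contains $\oT[1/|G|]$. The scheme $T_0=\Spec\cO(\oT)$ is finite over $B$, and by rigidity the torsor descends to $T_0[1/|G|]$. Apply Lemma~\ref{lem:models} again, to $T_0$ and the divisor of the integer $|G|$. The new $\oT$ is a normalized blow-up of an affine scheme in an ideal containing a power of $|G|$. Its exceptional divisor $F$ is anti-ample and lies in positive characteristic, where all points are good. As before, Lemma~\ref{lem:taylor} and Proposition~\ref{prop:runge} show that the new $T$ is semiaffine.
\end{proof}

It remains to prove the two lemmas that produce functions.

\begin{lemma}\label{lem:liouville}
Let $k$ be an algebraically closed $B$-field, and let $T$ be a normal $k$-variety with $\cO(T)=k$. Then every element of $\Cov(T)$ comes from $\Cov(k)$.
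\end{lemma}

\begin{proof}
Let $P$ be the underlying torsor. It suffices to show that the $P_t$, $t\in T(k)$, are all isomorphic. The section then takes finitely many values on $T(k)$, and it is constant by separatedness. Given two points $t$, Bertini's theorem gives a smooth curve in $U_k$ over which a connected Galois cover trivializing both torsors stays connected. So we may forget the marking and replace $U_k$ by a smooth connected curve $C$, with compactification $\overline C$.

Fix $t$, and let $Y$ be the $G\times G$-torsor $P\times_CP_t$ on $C\times T$. In this proof, put $K=k(T)$. We may replace $T$ by its normalization in a finite extension of $K$, as this preserves $\cO(T)=k$. So we may assume that the normalization of $\overline C_K$ in $Y_K$ is smooth, and that its boundary points are rational. Let $x\in k(C)$ be a uniformizer at a point of $\overline C\setminus C$. The points $y_1,\ldots,y_m$ above it have a common ramification index $e$. We may assume that they have uniformizers $\pi_j$ with $\pi_j^e\equiv x\bmod\pi_j^{e+1}$. The elements $\pi_j^i$, $0\leq i<e$, form a basis of $Q_K=\prod_jK[[\pi_j]]$ over $K[[x]]$. Let $\gamma\in K^\times$ be the leading coefficient of its discriminant.

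Let $\cO\subset K$ be a discrete valuation ring with centre on $T$. The normalization $\overline Y$ of $\overline C_\cO$ in $Y_K$ is finite flat, and \'etale over $C_\cO$. Its completion $Q$ along $x=0$ is a free $\cO[[x]]$-module whose discriminant is a unit times a power of $x$. Filter $Q/xQ\subset Q_K/xQ_K$ by powers of the radical. For $0\leq i<e$, the graded piece $Q^i$ is a lattice in $\bigoplus_jK\pi_j^i$. If $a\in Q$ has class $(a_j\pi_j^i)_j$ in $Q^i$, then $a^e/x^i\in Q$, because $Q/x^iQ$ embeds in $Q_K/x^iQ_K$. The values $a_j^e$ of this element are integral over $\cO$. Hence
\[
Q^i\subset\bigoplus\nolimits_j\cO\pi_j^i.
\]
Let $c\in\cO$ be the product of the determinants of these inclusions. Computing the discriminant of $Q$ in a basis adapted to the filtration gives $c^2\gamma\in\cO^\times$. In particular $\gamma^{-1}\in\cO$. Applying this to the prime divisors of $T$, we get $\gamma^{-1}\in\cO(T)=k$.

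It follows that $c$ is a unit for every $\cO$, so that the inclusions are equalities. The case $i=0$ shows that $Q$ is a product of $m$ factors. If $e>1$, the case $i=1$ shows that each factor is a power series ring over $\cO$; for $e=1$ this is clear. Thus $\overline Y$ is smooth and proper over $\cO$.

Choose $\cO$ with centre $t$. The connected components of the two geometric fibres of $\overline Y$ correspond equivariantly. In the special fibre, some component has its stabilizer in the diagonal of $G\times G$. The same is then true in the generic fibre, which means that $P_{\overline K}\cong(P_t)_{\overline K}$. As $t$ was arbitrary, we are done.
\end{proof}

\begin{lemma}\label{lem:taylor}
Let $\oT$ be projective over an affine $B$-scheme of finite type, let $T\subset\oT$ be open, and let $T\to\Cov$ be proper. Then any ample line bundle $\mathcal A$ on $\oT$ has a power that detects the boundary.
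\end{lemma}

\begin{proof}
Let $P\to U_T$ be the torsor, and extend its sheaf of functions to a coherent sheaf $\cE$ on $U_{\oT}$. As $U$ is affine, we may assume that $\cE\otimes\mathcal A$ is generated by finitely many global sections. Along the marked point, $P$ is formally isomorphic to $U_T$. So these sections have Taylor expansions in the coordinates $x=(x_1,\ldots,x_N)$, with coefficients in $H^0(T,\mathcal A)$.

Suppose that these coefficients are bounded on a boundary arc $V$. We may assume that its fraction field $K$ is algebraically closed; let $k$ be its residue field. Since $\cO(U_V)\subset V[[x]]$, Taylor expansion embeds the ring of functions on the marked component of $P_K$ in $V[[x]]\otimes_VK$. Let $R$ be the integral closure of $\cO(U_V)$ in this ring of functions. The supremum norm on $V[[x]]\otimes_VK$ is multiplicative, so $R\subset V[[x]]$.

The kernel of $R\to k[[x]]$ is a prime over the Gauss point. It defines an extension of the Gauss valuation whose residue field lies in $\Frac k[[x]]$, and is therefore separable over $k(x)$. The Gauss valuation has divisible value group. It is also defectless, by the stability theorem of Grauert--Remmert; see \cite[Theorem 1.1]{Kuhlmann}. As the component is Galois over $U_K$, it follows that $P_K$ is unramified. By Lemma~\ref{lem:purity}(ii) it extends over $V$. Since $T\to\Cov$ is proper, the arc lies in $T$, a contradiction.
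\end{proof}

\section{Degrees and discriminants}\label{sec:disc}

For a complex $A$ on $\PP^n_T$, let $\cR_iA$ be the complex on $\Gr_{i,T}$ obtained by pulling back to the universal $i$-plane and pushing forward. Its stalk at $H$ is $R\Gamma(H,A)$.

Let $H_i\subset\PP^n$ be the span of the first $i+1$ coordinate points. For $i\geq1$, choose two distinct coordinate hyperplanes $H',H''\subset H_i$. Let $\mathcal J_i$ be the extension of the constant sheaf on $H_i\setminus(H'\cup H'')$ by $j_!$ across $H'$ and by $Rj_*$ across $H''$. Let $\mathcal J_0$ be the constant sheaf on $H_0$. With the maps
\[
\mu:\PP^n\times\GL_{n+1}\to\PP^n\times\PP^n,\quad(x,g)\mapsto(x,g^{-1}x),\qquad q:\PP^n\times\GL_{n+1}\to\GL_{n+1},
\]
we put
\[
\Phi_iA=Rq_*\mu^*(A\boxtimes\mathcal J_i)[i-n],\qquad\Phi A=\bigoplus\nolimits_i\Phi_iA.
\]
The complex $\mathcal J_i$ is an iterated extension of $\Lambda_{H_i}$, $\Lambda_{H'}[-1]$, $\Lambda_{H''}(-1)[-1]$ and $\Lambda_{H'\cap H''}(-1)[-2]$. So up to shifts and twists, $\Phi_iA$ is an iterated extension of smooth pullbacks of $\cR_iA$, of $\cR_{i-1}A$ (twice), and of $\cR_{i-2}A$. In particular, $\cR_i$ and $\Phi_i$ commute with base change and preserve universal local acyclicity.

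\begin{proposition}\label{prop:phi}
Over an algebraically closed field, the generic stalk of $\Phi$ is an exact faithful functor from constructible perverse $\Lambda$-sheaves on $\PP^n$ to $\Lambda$-modules. If $A$ is $\Lambda$-flat, the generic stalk of $\Phi_iA$ is free of rank $d_i(A)$.
\end{proposition}

\begin{proof}
The map $\mu$ is smooth. So on the geometric generic fibre of $q$, the complex $\mu^*(A\boxtimes\mathcal J_i)[i-n]$ is perverse. By the K\"unneth formula and smooth base change, it is a $!$-extension from the affine scheme $g(H_i\setminus H')$ and a $*$-extension from the affine scheme $g(H_i\setminus H'')$. By Artin vanishing its cohomology lies in degree $0$. This gives exactness. If the support of $A\neq0$ has codimension $c$, then the generic stalk of $\Phi_cA$ is a nonempty sum of generic stalks of $A$ on its support. This gives faithfulness. If $A$ is flat, the generic stalk is a perfect complex whose reduction lies in degree $0$, so it is free. The filtration of $\mathcal J_i$ gives its rank.
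\end{proof}

For a constructible complex $\cK$ of $\FF$-modules on a smooth curve over an algebraically closed field, consider the conductor divisor
\[
a(\cK)=\sum\nolimits_x(\rk\cK_{\overline\eta}-\rk\cK_x+\mathrm{Sw}_x\cK)[x],
\]
where all terms are alternating sums. If $\cK$ is perverse, then $-a(\cK)$ is effective, and $\cK$ is lisse outside its support.

Let $A$ be a perverse $\FF$-sheaf on $\PP^n_k$, with $k$ algebraically closed, and let $1\leq i\leq n$. Let $\Pi_i$ be the variety of pairs consisting of an $i$-plane and an $(i-2)$-plane inside it. Such a pair defines a line in $\Gr_{i-1}$, called a pencil. The universal pencil is smooth over $\Gr_{i-1}$ with geometrically irreducible fibres, and the pencils through a point span the tangent space there. So a prime divisor of degree $e$ meets the geometric generic pencil $C$ transversally, in $e$ conjugate points. There is therefore a unique divisor $D_i(A)$ on $\Gr_{i-1,k}$ with
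\[
D_i(A)|_C=-a(\cR_{i-1}A|_C[i-n]).
\]
For a $\Lambda$-flat perverse sheaf, we put $D_i(A)=D_i(\overline A)$.

\begin{proposition}\label{prop:disc}
The divisor $D_i(A)$ is effective of degree $d_i(A)$, and is additive in short exact sequences. The complex $\cR_{i-1}A$ is lisse at the generic point of every prime divisor not contained in $D_i(A)$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda=\FF$. Let $H$ be the generic $i$-plane. The complex $\cR_{i-1}A|_C[i-n]$ is the direct image of a perverse sheaf under the generic pencil of hyperplanes in $H$. By the weak Lefschetz theorem for the Radon transform \cite[Chapter IV]{KW}, its perverse cohomology sheaves in nonzero degrees are constant. This gives effectivity, and shows that the complex is lisse outside $D_i(A)|_C$. A point where $C$ meets a prime divisor is a geometric generic point of that divisor, so the last assertion follows by looking at specialization maps. The complex $\cR_{i-1}A|_C$ has generic rank $\chi_{i-1}$ and Euler characteristic $\chi_i+\chi_{i-2}$. The Grothendieck--Ogg--Shafarevich formula now gives the degree.
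\end{proof}

\begin{proposition}\label{prop:discfamily}
Let $A$ be a family on $\PP^n_T/T$.
\begin{enumerate}
\item[{\rm (i)}] The degrees of $A_t$ are constructible functions of $t$, and can only drop under specialization. For $T=\Spec V$, they are constant if and only if $\Phi A_K$ is unramified.
\item[{\rm (ii)}] If the degrees are constant, equal to $\bd$, then there is a unique element of $\Ch_\bd^h(T)$ whose value at each geometric point $t$ is $D(A_t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Proposition~\ref{prop:phi} and \eqref{eq:gauss}. In (ii) we may assume that $\Lambda=\FF$ and that $T$ is of finite type over $\Zl$. Uniqueness is clear, so we may work h-locally. We may thus assume that $T$ is integral, and that the discriminant of the generic fibre comes from a morphism $T\to\Ch_\bd$. Any point of $T$ is the centre of a discrete valuation of the function field, or is the generic point. So it suffices to show that $D_i$ commutes with specialization over a valuation ring $V$ that is algebraic over a discrete valuation ring.

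By (i), each $\Phi_jA$ is lisse at the Gauss point. By induction on $j$, so is each $\cR_jA$. Let $V'$ be the strict henselization of $\Pi_{i,V}$ at its Gauss point, and let $\cK$ be the pullback of $\cR_{i-1}A[i-n]$ to the pencil $\PP^1_{V'}$. Its geometric generic fibre $\cK_{\overline\eta}$ and its special fibre $\cK_s$ compute the two discriminants. Let $\Psi$ be the nearby cycles of $\cK_{\overline\eta}$, formed over the absolute integral closure of $V'$. We claim that $\cK_s\to\Psi$ is an isomorphism.

By smooth base change, $\cK=Rj_*j^*\cK$. All finite extensions of $\Frac V'$ have degree a power of the residue characteristic exponent. Taking traces, we see that $\cK_s\to\Psi$ is injective on perverse cohomology sheaves. It is an isomorphism at the generic point, where $\cK$ is lisse. In nonzero degrees both perverse cohomology sheaves are constant, by weak Lefschetz and the $t$-exactness of nearby cycles, so they agree. In degree $0$ the cokernel has finite support. Its Euler characteristic is $\chi(\cK_{\overline\eta})-\chi(\cK_s)$, which is zero because the degrees determine the $\chi_j$. This proves the claim.

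We now use Deligne's formula \cite[Th\'eor\`eme 5.1.1]{Laumon}. In its additive form, it says that for a complex on a smooth curve over a strictly henselian trait that is lisse at the generic point of the special fibre, the divisor $a(\Psi)$ is the specialization of $a(\cK_{\overline\eta})$. This gives the result.
\end{proof}

\section{Boundedness}

A class of constructible complexes on $\PP^n$, over varying algebraically closed fields, is \emph{bounded} if all of its members are geometric fibres of one constructible complex on $\PP^n_T$, for some $T$ of finite type over $\Zl$.

\begin{theorem}\label{thm:bounded}
The $\Lambda$-flat perverse sheaves of degrees $\bd$ form a bounded class.
\end{theorem}

\begin{proof}
We use two consequences of generic base change \cite{Deligne} and noetherian induction. First, the simple constituents of the perverse cohomology sheaves of a bounded class are bounded. Indeed, a composition series at a geometric generic point spreads out, since intermediate extensions commute with base change and geometric monodromy groups are constant over a dense open set. Second, extensions of members of two bounded classes are bounded. Indeed, over a stratification of the product of the bases, the finite groups $\mathrm{Ext}^1$ form a locally constant sheaf.

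Put $d=\sum d_i$. By Proposition~\ref{prop:phi}, our sheaves have length at most $rd$. So it suffices to bound simple perverse $\FF$-sheaves $A$ whose degrees are at most $d$. Write $A$ as the intermediate extension of a local system $\cE$ on a dense open subset of a subvariety $Z$, of dimension $m$ and codimension $c$. Then $d_c(A)=\deg Z\cdot\rk\cE$, so $Z$ lies in a bounded family. We may assume that $m\geq1$.

Let $\pi:Z\to\PP^m$ be a general linear projection, and let $A'=\pi_*A$. The preimages of points and lines are sections of $Z$ by $c$-planes and $(c+1)$-planes. Hence $d_0(A')=d_c(A)$ and $d_1(A')=d_{c+1}(A)$. Let $\rho:X'\to\PP^m$ be the normalization in the Galois extension cut out by the generic stalk of $A'$. Its degree is at most $|\GL_d(\FF)|$. By Proposition~\ref{prop:disc}, its reduced branch divisor $E$ has degree at most $d$, and on the geometric generic line the Swan conductors are at most $d$. On that line, the ramification groups $\Gamma^u$ in upper numbering therefore vanish for $u>d$. So the different has valuation
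\[
\int_{-1}^\infty(1-|\Gamma^u|^{-1})\,du\leq d+1,
\]
where a uniformizer of the line has valuation $1$. By Lemma~\ref{lem:different}, the different of $\rho$ is at most $m(d+1)\rho^*E$.

The trace form identifies $\rho_*\omega_{X'}(m+1)=(\rho_*\cO_{X'})^\vee$ with the inverse different. This sheaf thus embeds in $\rho_*\cO_{X'}(e)$, where $e=md(d+1)$. By Lemma~\ref{lem:generation}, the sections of $\rho^*\cO(e)$ span the function field of $X'$ over that of $\PP^m$. A general section is a primitive element, and the coefficients of its minimal polynomial are forms of bounded degree. So $X'$ is birational to a finite flat $\PP^m$-scheme $X''$ that lies in a bounded family.

The schemes $Z\times_{\PP^m}X''$ then form a bounded family of finite $\PP^n$-schemes. Generically $\cE$ is a quotient of $\pi^*\pi_*\cE$, so it becomes trivial on this cover of $Z$. Hence $A$ is a constituent of a perverse cohomology sheaf of the direct image of the constant sheaf from $Z\times_{\PP^m}X''$. These are bounded.
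\end{proof}

Two lemmas were needed. The first passes from a generic pencil to the ambient space, where the residue field extensions may be inseparable.

\begin{lemma}\label{lem:different}
Let $X'\to\PP^m_k$ be the normalization in a finite separable extension, with $k$ algebraically closed, and let $E\subset\PP^m$ be a prime divisor with local equation $t$. Suppose that the different of the induced cover of smooth curves over the geometric generic line divides $t^a$ at the points over $E$. Then the different of $X'$ divides $t^{am}$ at the prime divisors over $E$.
\end{lemma}

\begin{proof}
Let $\cO$ be the local ring at $E$ and $\cO'$ its normalization in $X'$. Let $\cO_1$ be the local ring of the universal line at the preimage of $E$. Let $\partial_1,\ldots,\partial_m$ be a basis of the derivations of $\cO$. A local generator of the vector fields along the lines acts on $\cO$ as $\sum u_j\partial_j$ with $u_j\in\cO_1$. The residues of the $u_j$ are linearly independent over $k(E)$, because the lines through a point span its tangent space.

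By assumption, $t^a\sum u_j\partial_j$ preserves integral elements on the cover of the generic line. The ring $\cO'\otimes_\cO\cO_1$ is normal, so it contains $\sum u_jt^a\partial_jy$ for all $y\in\cO'$. The $u_j$ span a free $\cO$-submodule of $\cO_1$ with torsion-free quotient. It follows that $t^a\partial_jy\in\cO'$ for each $j$. Thus $t^a$ kills the cokernel of the map of tangent sheaves, and the Jacobian determinant divides $t^{am}$.
\end{proof}

The second is a standard use of the Frobenius trace; compare \cite{Schwede}.

\begin{lemma}\label{lem:generation}
Let $\rho:X'\to\PP^m_k$ be a finite surjection from a normal variety. Then $\rho_*\omega_{X'}(m+1)$ is generated by global sections at the generic point.
\end{lemma}

\begin{proof}
In characteristic $p$, the trace $F^e_*\rho_*\omega_{X'}\to\rho_*\omega_{X'}$ of Frobenius is generically surjective. For large $e$, the sheaf $(F^e_*\rho_*\omega_{X'})(m+1)$ is $0$-regular by Serre vanishing, hence globally generated. In characteristic $0$, use instead the direct image of the canonical sheaf of a resolution. Its twist by $\cO(m+1)$ is $0$-regular by Grauert--Riemenschneider and Kawamata--Viehweg vanishing.
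\end{proof}

\section{Moduli of perverse sheaves}

We can now assemble the moduli stack. We first work with $X=\PP^n$ over $\Zl$, and write $G=G_\bd$.

Let $B\subset\Ch_\bd$ be the affine open set where, for each $i$, no coordinate $(i-1)$-plane lies on $D_i$. Let $U\subset\GL_{n+1,B}$ be the set of $g$ such that no $g$-translate of a coordinate $(i-1)$-plane lies on $D_i$. This is an affine open subset of the space of matrices. It contains the identity, which we take as the origin. Let $\Cov$ be the sheaf of Theorem~\ref{thm:covers} for $U$ and $G$. For a $B$-scheme $T$, let $\cP_B(T)$ be the groupoid of families of degrees $\bd$ whose discriminant is the given map $T\to B$.

\begin{lemma}\label{lem:torsor}
To $A\in\cP_B(T)$ one can attach a $G$-torsor $P(A)$ on $U_T$, compatibly with isomorphisms and base change. Locally for the h-topology on $T$, it agrees with the torsor of bases of the $\Phi_iA$ over a fibrewise dense open subset.
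\end{lemma}

\begin{proof}
As $U_T$ is smooth over $T$, restriction of torsors to a fibrewise dense open subset is fully faithful. So we may work h-locally, and assume that $T$ is integral, regular and of finite type over $\Zl$. Choose a hypersurface in the generic fibre outside of which $\Phi A$ is a local system. After a further alteration, we may assume that its closure contains no fibre. By Lemma~\ref{lem:purity}(i), $\Phi A$ is a local system outside this closure. By Proposition~\ref{prop:disc} and the definition of $U$, it is lisse in codimension one on the generic fibre of $U_T$. Zariski--Nagata purity gives the extension to $U_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Proposition~\ref{prop:discfamily}. Let $\cM(T)$ be the groupoid of $A\in\cP_B(T)$ together with a trivialization of $P(A)$ along the identity. Then $\cP_B=[\cM/G]$, and there is a map $\cM\to\Cov$. We check that Proposition~\ref{prop:quotient} applies to $\cM$.

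\emph{It is a separated sheaf of sets.} An automorphism that preserves the trivialization acts trivially on $P(A)$. By Proposition~\ref{prop:phi} it is trivial on every geometric fibre. It is then trivial over every $V$, hence trivial. The map $\cM(V)\to\cM(K)$ is injective by Theorem~\ref{thm:HS}(ii). Given two families over an integral $T$, the finite groups of homomorphisms between their fibres form a locally constant sheaf over a dense open subset, by generic base change. After shrinking further, so do the isomorphisms that respect the trivializations. So the set where two sections agree is constructible.

\emph{It is rigid.} Consider a section over a smooth proper connected curve $C$ over an algebraically closed $B$-field $k$, and let $K=\overline{k(C)}$. The discriminant of $A_K$ is defined over $k$, and so is $P(A_K)$, by Lemma~\ref{lem:liouville}. By Lemma~\ref{lem:definition} below, $A_K$ comes from a sheaf $A_0$ over $k$. By Theorem~\ref{thm:HS}(ii), all closed fibres are isomorphic to $A_0$. So the section takes finitely many values on $C(k)$, and it is constant by separatedness.

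\emph{The map $\cM\to\Cov$ is proper.} Suppose that $A_K\in\cM(K)$ and that $P(A_K)$ extends over $V$. Then $\Phi A_K$ is unramified. By Proposition~\ref{prop:discfamily}, the family over $V$ extending $A_K$ has constant degrees and the required discriminant. Its torsor is the given one, since $U_V$ is normal.

\emph{There is a proper surjection $T\to\cM$ with $T$ of finite type.} Take the complex given by Theorem~\ref{thm:bounded}. Stratify its base, and keep the strata over which it is a family of degrees $\bd$. Pass to an h-cover on which the discriminant is a morphism, restrict to $B$, and add a trivialization. This gives finitely many integral affine $B$-schemes of finite type with maps to $\cM$ that are jointly surjective on geometric points. Compactify each of them over $B$, with a Cartier divisor as boundary, and apply Proposition~\ref{prop:extend}. We get a family over a normal projective $B$-scheme $\oT$. Let $T\subset\oT$ be the open set where the degrees are $\bd$. The discriminant on $T$ is the structure map, since this holds generically. The trivialization extends by normality. The resulting map $T\to\cM$ is proper, by properness of $\oT$ and Theorem~\ref{thm:HS}(ii). Its image is closed and contains the generic points of the schemes that we started with, so it is all of $\cM$.

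Now $T\to\Cov$ is proper. By Theorem~\ref{thm:covers} and \eqref{eq:graph}, we may assume that $T$ is semiaffine. By \eqref{eq:tame}, it is proper over $B[1/|G|]$. Proposition~\ref{prop:quotient} gives $\cM=M^h$ with $M$ affine of finite type. Over $B[1/|G|]$ the scheme $M$ is also proper, hence finite. Replacing $T$ by $T\times G$ makes the construction $G$-equivariant.

Any closed point of $\Ch_\bd$ lies in a translate of $B$ by an element of $\GL_{n+1}(\overline{\FF}_p)$, and this element lifts to an \'etale $\Zl$-algebra. These translates give the required cover, which proves the theorem for $\PP^n$.

For general $X$ we may assume that $S$ is of finite type over $\Zl$, by approximation. Families on $X$ are the families on $\PP^n_S$ that vanish outside $X$. This condition is constructible, and it is stable under specialization by Theorem~\ref{thm:HS}(ii). So it defines a $G$-stable closed subscheme of $M_S$.
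\end{proof}

The rigidity of $\cM$ rested on the following lemma.

\begin{lemma}\label{lem:definition}
Let $k\subset K$ be algebraically closed fields, and let $A$ be a $\Lambda$-flat perverse sheaf on $\PP^n_K$. If $D(A)$ and the generic local system of $\Phi A$ are defined over $k$, then so is $A$.
\end{lemma}

\begin{proof}
Extension groups do not change from $k$ to $K$, so it suffices to treat a simple constituent $A'$ of $A$. Let $Z$ be its support, of codimension $c$, and let $\cE$ be its generic local system. If $c>0$, then $\cR_{c-1}A'$ vanishes generically, but not at the generic point of the Chow hypersurface of planes meeting $Z$. By Proposition~\ref{prop:disc}, this hypersurface is a component of $D_c(A)$. So $Z$ is defined over $k$.

For any $k$-variety $Y$, the absolute Galois group of $K(Y)$ surjects onto that of $k(Y)$. Hence a subquotient of a generic local system defined over $k$ is again defined over $k$. This applies to $\Phi_cA'$, by exactness. Consider the $k$-variety
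\[
J=\{(z,g)\in Z\times\GL_{n+1}:z\in gH_c\}.
\]
It is generically finite over $\GL_{n+1}$, and generically $\Phi_cA'$ is the direct image of $\cE|_J$. So $\cE|_J$ is a quotient of the pullback of $\Phi_cA'$, and is defined over $k$ on a dense open subset of $J_K$. The map $J\to Z$ is a Zariski locally trivial fibration. It has a rational section defined over $k$ that meets this open subset. Pulling back along it shows that $\cE$, and hence $A'$, is defined over $k$.
\end{proof}

Let us also justify Remark~\ref{rem:adic}. Degrees and discriminants depend only on $\overline A$. So Theorem~\ref{thm:HS}(ii) shows that reduction from $\cO_L/\lambda^{r+1}$ to $\cO_L/\lambda^r$ gives a proper map between the sheaves $\cM$. Its graph is affine, hence finite over the target.

\begin{proof}[Proof of Corollary~\ref{cor:field}]
For an absolutely weakly normal scheme $T$ we have $M^h(T)=M(T)$, by \cite[Theorem 8.16]{Rydh}. Such schemes are the seminormal ones in characteristic $0$, and the perfect ones in characteristic $p$. On these schemes, the stack $\cP^\bd_{X/k}$ is therefore \'etale locally over $\Ch_{\bd,k}$ the quotient by $G_\bd$ of the seminormalization, resp.~the perfection, of $M$. So it is a separated Deligne--Mumford stack. Its coarse space is affine over $\Ch_{\bd,k}$, and finite in characteristic $0$. In characteristic $0$ the degrees are locally constant in any family, by Proposition~\ref{prop:discfamily}(i).
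\end{proof}

We end with good reduction.

\begin{proof}[Proof of Theorem~\ref{thm:goodreduction}]
We start with (i). The graph of an element of $\Ch_\bd^h(S)$ is closed in $\Ch_{\bd,S}$ and maps bijectively to $S$. So the conditions are necessary, by Proposition~\ref{prop:discfamily}.

Conversely, suppose that they hold. By Theorem~\ref{thm:HS}(iii) extensions are unique, so we may work \'etale locally on $S$. The finite map $S^\flat\to S$ is generically radicial and $S$ is normal, so it is a universal homeomorphism. We may thus assume that $S$ is affine and that $S^\flat$ maps to one of the charts $B$. The $G_\bd$-torsor of trivializations at $\eta$ extends over the points of codimension one. By purity it extends over $S$, and we may assume that it is trivial. We obtain a point of $M^h(\eta)$, that is, a point of the affine scheme $M$ over a purely inseparable extension of the function field. By assumption, its coordinates are integral over every local ring of $S$ of codimension one. So they are integral over $S$. They generate a finite universal homeomorphism $S'\to S$ with a map $S'\to M$. The resulting family over $S'$ descends to $S$. For $\Lambda=\cO_L$, apply this modulo each $\lambda^r$. The extensions are compatible by uniqueness.

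In (ii), finitely many translates of $B$ by elements of $\GL_{n+1}(\mathbb Q)$ cover $\Ch_{\bd,\mathbb Q}$. Choose a finite extension of the function field that splits the torsor of trivializations in each chart containing $D(A)$. Let $S''$ be the normalization of $S^\flat$ in it. As $M\to B$ is finite, the generic point of $S''$ extends to a map to $M$ over each chart. The resulting families glue by Theorem~\ref{thm:HS}(iii). Conversely, a family over $S'$ has constant degrees, so its discriminant is an element of $\Ch_\bd^h(S')=\Ch_\bd(S')$. The induced map $S'\to\Ch_{\bd,S}$ sends the generic point to $D(A)$, and so factors through $S^\flat$.
\end{proof}

\end{document}
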